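\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\St{\mathscr S}
\newcommand\Cl{\mathscr C}
\newcommand\Pf{\mathscr P_{\mathrm{fin}}(\Z)}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\one{\mathbf1}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positivity at high temperature]{Macdonald-level convolution and positivity of matrix addition at high temperature}
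\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The $\ga$-convolution is the high-temperature limit of the addition of $\beta$-random matrices. It is defined through moments, and its positivity was left open by the authors who introduced it. We prove that it preserves positivity for every $\ga>0$ and extends continuously to all probability measures on the line. We also prove positivity of the quantized $\ga$-convolution on the limit shapes of signatures. Both results are degenerations of a convolution theorem for infinite $q$-sparse particle configurations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper deals with the operations on measures that arise, at high temperature, from the addition of random matrices and from the multiplication of Jack and Macdonald polynomials. We prove that these operations produce probability measures.

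Let $a,b\in\R^N$ and $\theta=\beta/2>0$. For $\beta=1,2,4$, take two independent uniformly rotated self-adjoint matrices with spectra $a$ and $b$. The spectrum $c$ of their sum is characterized by
\begin{equation}\label{eq1.Bessel}
\E\, B_c(x;\theta)=B_a(x;\theta)B_b(x;\theta),
\end{equation}
where $B_a(x;\theta)$ is the multivariate Bessel function. For other values of $\theta$ there are no matrices, but \eqref{eq1.Bessel} still defines the `law' of $c$ as a generalized function of total mass $1$. It is a long-standing conjecture that this law is positive; see R\"osler \cite{Ros}, Gorin--Marcus \cite{GM}, and the recent survey of R\"osler and Voit \cite{RV}. The discrete counterpart is the nonnegativity of the Littlewood--Richardson coefficients of Jack polynomials, a weak form of Stanley's conjecture \cite{Sta}.

Benaych-Georges, Cuenca, and Gorin \cite{BCG} and Mergny and Potters \cite{MP} considered the \emph{high-temperature regime}
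$$
N\to\infty, \qquad \theta\to0, \qquad \theta N\to\ga\in(0,\infty).
$$
Here the moments of the empirical measure of $c$ have limits, which depend only on the limiting empirical measures of $a$ and $b$. The resulting operation, the \emph{$\ga$-convolution}, interpolates between the classical convolution ($\ga\to0$) and the free convolution ($\ga\to\infty$). Being a limit of objects that are not known to be positive, it is defined only as an operation on sequences of moments. Both papers leave open the following problem.

\smallskip

\emph{Is the $\ga$-convolution of two probability measures a probability measure?}

\smallskip

Cuenca and Do\l\k{e}ga \cite{CD} carried out the same limit transition for products of Jack polynomials. They obtained the \emph{quantized $\ga$-convolution}, for which the same problem arises.

We give affirmative answers in both cases. To do so we move the problem up to the level of Macdonald polynomials, as Olshanski \cite{Ols} did for the large-$N$ limit of beta ensembles. At that level the problem becomes a statement about zeros, which can be proved by induction.

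Here are the precise definitions and statements.

\subsection{The three convolutions}

The distribution function of a probability measure $\mu$ on $\R$ is denoted by $F_\mu(x):=\mu((-\infty,x])$. We write $\mu\preceq\wt\mu$ if $F_\mu\ge F_{\wt\mu}$ everywhere. A commutative operation $\circ$ on measures is called \emph{monotone} if $\mu\preceq\wt\mu$ implies $\mu\circ\nu\preceq\wt\mu\circ\nu$. The convex hull of the support of $\mu$ is denoted by $[\mu]$, and $\Pf$ is the set of finitely supported probability measures on $\Z$.

\subsubsection{The $\ga$-convolution}

For a probability measure $\mu$ with finite moments, define numbers $d_k(\mu)$ by the identity of formal series
\begin{equation}\label{eq1.d}
\exp\Big(\ga\sum_{k\ge1}\frac{z^k}k\int x^k\mu(dx)\Big)=\sum_{k\ge0}\frac{(\ga)_k}{k!}\,d_k(\mu)z^k,
\end{equation}
where $(\ga)_k=\ga(\ga+1)\cdots(\ga+k-1)$. The numbers $d_1,\dots,d_k$ and the first $k$ moments are polynomials in each other. The $\ga$-cumulants of \cite{BCG} are, up to fixed factors, the coefficients of $\log\sum_k d_k(\mu)z^k/k!$, and the $\ga$-convolution adds them. Thus $\omega=\mu\boxplus_\ga\nu$ means that
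\begin{equation}\label{eq1.add}
d_k(\omega)=\sum_{j=0}^k\binom kj d_j(\mu)d_{k-j}(\nu), \qquad k=1,2,\dots\,.
\end{equation}

For compactly supported $\mu$ one has
\begin{equation}\label{eq1.MK}
d_k(\mu)=\E D_\mu^k,
\end{equation}
where $D_\mu$ is the mean of the Dirichlet random measure with parameter $\ga\mu$. This is the Markov--Krein identity, see Cifarelli--Regazzini \cite{CR} and Kerov \cite{Ker}. So the problem asks whether a sum of two independent Dirichlet means of order $\ga$ is again a Dirichlet mean of order $\ga$.

\subsubsection{The quantized $\ga$-convolution}\label{sect1.1.2}

To a probability measure $m$ on $\Z$ we assign the probability measure $\rho_m$ on $\R$ with density $1/\ga$ on the set
$$
\bigcup_{j\in\Z}\,[\,j+\ga F_m(j-1),\; j+\ga F_m(j)\,].
$$
Equivalently, $\rho_m$ is the law of $F_m^{-1}(U)+\ga U$, where $U$ is uniform on $(0,1)$ and $F_m^{-1}$ is the quantile function. The measures $\rho_m$ are exactly the probability measures that occur as high-temperature weak limits of
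$$
\frac1N\sum_{i=1}^N\delta_{\la_i+\theta(N-i)}, \qquad \la=(\la_1\ge\dots\ge\la_N)\in\Z^N.
$$
Here $m$ is the limit of $m_\la:=N^{-1}\sum_i\delta_{\la_i}$.

If $m$ is supported by $\{A,\dots,B\}$, we define a Laurent polynomial $C_m(u)=\sum_{x=A}^B c_xu^x$ by the identity of polynomials in $\zeta$
\begin{equation}\label{eq1.c}
\prod_{A\le j<B}\big(\zeta-j-\ga F_m(j)\big)=\sum_{x=A}^B c_x\prod_{A\le j<B}\big(\zeta-j-\ga\one_{j\ge x}\big).
\end{equation}
Setting $\zeta=A,\dots,B$ gives a nondegenerate triangular system for the $c_x$. Clearly $C_m$ does not depend on the choice of $A$ and $B$, and $C_m(1)=1$. For $m=m_\la$ and $\ga=\theta N$, the function $C_m(u)$ is the normalized Jack polynomial $P_\la(u,1,\dots,1)/P_\la(1,\dots,1)$, see Remark \ref{rem5.A}. The coefficients in
$$
\log C_m(u)=\sum_{n\ge1}\frac{\kappa_n}{n}(u-1)^n
$$
are therefore the quantized $\ga$-cumulants of \cite{CD}, up to conventions about normalization and the origin on the line. They are universal polynomials in the moments of $\rho_m$ (Lemma \ref{lemma6.A}). Hence $\kappa_n(\rho)$ makes sense for any $\rho$ with finite moments. The quantized $\ga$-convolution adds the $\kappa_n$.

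\subsubsection{The Macdonald level}

Fix $q,T\in(0,1)$ and set $(u;q)_k:=\prod_{i=0}^{k-1}(1-uq^i)$ for $0\le k\le\infty$. To $m\in\Pf$ we assign the particle configuration
\begin{equation}\label{eq1.y}
y_j=y_j(m):=q^j\,T^{F_m(j)}, \qquad j\in\Z.
\end{equation}
It is \emph{$q$-sparse}, meaning that $y_{j+1}\le qy_j$ for all $j$. We define the generating function $\Pi_m$ and the \emph{normalized coefficients} $\wh m(k)$ by
\begin{equation}\label{eq1.Pi}
\Pi_m(z):=\prod_{j\in\Z}\frac{1-y_jz}{1-q^jz}=\sum_{k\ge0}\frac{(T;q)_k}{(q;q)_k}\,\wh m(k)z^k.
\end{equation}
The factors with $j\ll0$ are equal to $1$. For $m=m_\la$ and $T=t^N$, the number $\wh m(k)$ is a value of the normalized one-row Macdonald polynomial with parameters $(q,t)$. The high-temperature regime is now $N\to\infty$, $t^N\to T$, with $q$ fixed. In this regime the product of Macdonald polynomials turns into the multiplication of normalized coefficients (Proposition \ref{prop5.B}).

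\subsection{The main results}

\begin{theorem}\label{thm1.A}
Let $q,T\in(0,1)$. For any $m,m'\in\Pf$ there is a unique $m''\in\Pf$ such that
$$
\wh{m''}(k)=\wh m(k)\,\wh{m'}(k), \qquad k=0,1,2,\dots\,.
$$
One has $[m'']\subseteq[m]+[m']$, and the operation $(m,m')\mapsto m''$ is monotone.
\end{theorem}

The next two theorems are obtained from it as $q\to1$.

\begin{theorem}\label{thm1.B}
Let $\ga>0$.

{\rm(i)} For any compactly supported probability measures $\mu,\nu$ on $\R$ there is a unique probability measure $\omega=\mu\boxplus_\ga\nu$ satisfying \eqref{eq1.add}. One has $[\omega]\subseteq[\mu]+[\nu]$.

{\rm(ii)} The operation $\boxplus_\ga$ has a unique weakly continuous extension to all probability measures on $\R$. The extension is commutative, associative, and monotone, and
\begin{equation}\label{eq1.contr}
\operatorname{dist}(\mu\boxplus_\ga\nu,\;\wt\mu\boxplus_\ga\nu)\le \operatorname{dist}(\mu,\wt\mu)
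\end{equation}
for both the Kolmogorov and the L\'evy metric.
\end{theorem}

\begin{theorem}\label{thm1.C}
Let $\ga>0$, and let $m,m'$ be probability measures on $\Z$ with finite moments of all orders. There is a probability measure $m''$ on $\Z$ with finite moments such that
$$
\kappa_n(\rho_{m''})=\kappa_n(\rho_m)+\kappa_n(\rho_{m'}), \qquad n=1,2,\dots\,.
$$
If $m,m'\in\Pf$, then $m''\in\Pf$ and $C_{m''}=C_mC_{m'}$.
\end{theorem}

Some restriction on the measures in Theorem \ref{thm1.C} is unavoidable, see subsection \ref{sect7.2}.

\subsection{Method of proof}

\subsubsection{The Macdonald-level formalism}

We take three ideas from \cite{Ols} and its companion paper \cite{Ols2}.

\smallskip

$\bullet$ At the Macdonald level, a large-$N$ limit object is an infinite sparse configuration accumulating at $0$. Its individual particles can be moved or deleted.

$\bullet$ Macdonald polynomials should be divided by a Pochhammer symbol in $t^N$. After that, the relevant expansion coefficients do not depend on the level, and adjacent levels are joined by stochastic links that preserve the normalized polynomials.

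$\bullet$ The family of interest should be viewed as the continuation of a \emph{degenerate series}.

\smallskip

In our setting the level is the parameter $T$, and the degenerate series is $T=q^{-n}$, $n=1,2,\dots$\,. There the series in \eqref{eq1.Pi} becomes a polynomial of degree $n$, and its normalized coefficients are the normalized one-column Macdonald polynomials in the inverse zeros. The step $n\to n-1$ is $T\to qT$, and it makes sense for $T\in(0,1)$ as well. In section \ref{sect3} we construct a stochastic link from level $T$ to level $qT$ that preserves all normalized coefficients.

\subsubsection{The induction}

For the degenerate series, the analogue of Theorem \ref{thm1.A} is a theorem of Lamprecht \cite{Lam}; see also Leake--Ryder \cite{LR}. From these papers we borrow the scheme of deleting a zero from one factor and applying two $q$-derivatives to the other.

Analytic continuation in $T$ does not preserve inequalities, so it is the proof that has to be continued. There are two obstacles. First, the chain of levels $T,qT,q^2T,\dots$ has no end, so there is no induction on the degree. We use instead the number of particles lying between the two densely packed tails of \eqref{eq1.y}. Second, the $q$-derivatives no longer preserve sparseness (subsection \ref{sect7.3}). They are, however, averages over the stochastic link, and every individual outcome of the link is sparse. We apply the induction hypothesis to the outcomes and average only afterwards.

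\subsection{Comments and open questions}

1. The closest earlier results belong to geometric function theory. Suffridge \cite{Suf} proved the convolution theorem for polynomials with separated zeros on the unit circle; this is the case $|q|=1$, $T=q^{-n}$. Its limit says that prestarlike functions of a given order are closed under the Hadamard product (\cite{Suf}, Ruscheweyh \cite{Rus}). In the present language, that is the positivity of the multiplicative $\ga$-convolution on the circle. The multiplicative convolution on the half-line (Proposition \ref{prop6.A}) corresponds in the same way to the universally prestarlike functions of Ruscheweyh, Salinas, and Sugawa \cite{RSS}. We use it as an intermediate step and do not claim it as new.

Scaling limits of these theorems offer another route to Theorem \ref{thm1.B}(i) and Theorem \ref{thm1.C}. We have not seen this connection made in the literature. To our knowledge, Theorems \ref{thm1.A}--\ref{thm1.C} are new. Our proofs use none of the results just listed.

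2. Lemma \ref{lemma6.B} is a half-plane version of the convex hull lemma of Ruscheweyh and Sheil-Small \cite{RSh}. The passage from \eqref{eq1.contr} to measures with unbounded support follows Bercovici and Voiculescu \cite{BV}.

3. We do not prove the positivity of \eqref{eq1.Bessel}, or of the Littlewood--Richardson coefficients, for finite $N$. What we obtain for finite $N$ is Proposition \ref{prop5.B}(i).

4. Xu \cite{Xu} defined a high-temperature convolution for rectangular matrices. It would be interesting to find the range of parameters in which it is positive.

\subsection{Organization of the paper}

Section \ref{sect2} contains three lemmas on rational functions. In section \ref{sect3} we introduce the classes of generating functions and the links between them. Section \ref{sect4} is the inductive argument. In section \ref{sect5} we prove Theorem \ref{thm1.A} and relate it to Macdonald polynomials. Theorems \ref{thm1.C} and \ref{thm1.B} are proved in section \ref{sect6}. Section \ref{sect7} contains a corollary and two examples.

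\section{Rational Stieltjes functions}\label{sect2}

Let $\C_+$ be the open upper half-plane. For $z\in\C_+$ set
$$
\Sigma_z:=\{w\in\C\setminus\{0\}:\ 0\le\arg w\le\pi-\arg z\}.
$$
This sector has angle less than $\pi$, so it is closed under addition.

\begin{definition}
We denote by $\St$ the set of nonzero functions of the form
$$
G(z)=s+\sum_{l=1}^r\frac{s_l}{1-\xi_lz}, \qquad r\ge0,\quad s\ge0,\quad s_l\ge0,\quad \xi_l>0.
$$
A formal power series is said to lie in $\St$ if it is the Taylor series of such a function.
\end{definition}

The set $\St$ is a convex cone containing the positive constants.

\begin{lemma}\label{lemma2.A}
{\rm(i)} A real rational function $G$, regular at $0$, lies in $\St$ if and only if $G(z)\in\Sigma_z$ for all $z\in\C_+$.

{\rm(ii)} If $H\in\St$ and $y>0$, then $1/(1-yzH(z))\in\St$.
\end{lemma}

\begin{proof}
(i) The numbers $1$ and $1/(1-\xi z)$, $\xi>0$, lie in $\Sigma_z$. This proves the `only if' part. Conversely, if $G(z)\in\Sigma_z$, then both $G(z)$ and $zG(z)$ have nonnegative imaginary part on $\C_+$. A real rational function with this property has the form
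$$
s+bz+\sum_l\frac{a_l}{p_l-z}, \qquad s,p_l\in\R,\quad b\ge0,\quad a_l>0.
$$
Write $G$ in this form; then $p_l\ne0$. Since $zG(z)$ has the same form, we get $b=0$, $s\ge0$, and $a_lp_l>0$. Hence $G\in\St$.

(ii) The numbers $1$ and $-yzH(z)$ have arguments in $[\arg z-\pi,0]$. Their sum is therefore nonzero and has argument in the same interval. Now apply (i).
\end{proof}

\begin{lemma}\label{lemma2.B}
Let $G(z)=\prod_{i=0}^L\dfrac{1-y_iz}{1-x_iz}$, where the $x_i,y_i$ are nonzero complex numbers.

{\rm(i)} If $x_0\ge y_0>x_1\ge y_1>\dots>x_L\ge y_L>0$, then
$$
G(z)=s+\sum_{i=0}^L\frac{s_i}{1-x_iz}, \qquad s=\prod_i\frac{y_i}{x_i}, \quad s_i\ge0.
$$

{\rm(ii)} Suppose $G\in\St$. Then the $y_i$'s can be matched bijectively with the $x_i$'s so that each pair $(y,x)$ satisfies $y=x$ or $0<y<x$. In particular, if all $x_i,y_i$ are positive and both lists are weakly decreasing, then $y_i\le x_i$ for all $i$.
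\end{lemma}

\begin{proof}
(i) We have
$$
s_i=\Big(1-\frac{y_i}{x_i}\Big)\prod_{l\ne i}\frac{x_i-y_l}{x_i-x_l},
$$
and every factor is nonnegative.

(ii) Write $G=s+\sum_{l=1}^rs_l/(1-\xi_lz)$ with $\xi_1>\dots>\xi_r>\xi_{r+1}:=0$ and $s_l>0$. Since $s=G(\infty)\ne0$, we have $s>0$. The function
$$
u\mapsto G(1/u)=s+\sum_l\frac{s_lu}{u-\xi_l}
$$
is positive at $0$, tends to $-\infty$ as $u\uparrow\xi_l$, and tends to $+\infty$ as $u\downarrow\xi_l$, for $l\le r$. So it has a zero in each of the $r$ intervals $(\xi_{l+1},\xi_l)$, and these are all its zeros. We match the zero in $(\xi_{l+1},\xi_l)$ with $\xi_l$. The remaining $y_i$'s cancel against the remaining $x_i$'s.
\end{proof}

The next lemma is a form of a standard property of interlacing sequences of polynomials, cf.\ Fisk \cite{Fisk}.

\begin{lemma}\label{lemma2.C}
Let $h_0,\dots,h_L$ be power series with constant term $1$ such that $h_i/h_l\in\St$ whenever $i<l$. Let $x_0>\dots>x_L>0$, and let $(\si_0,\dots,\si_L)$ be a probability vector. Then
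$$
H:=\frac{\sum_i\si_ix_ih_i}{\sum_i\si_ih_i}\in\St.
$$
\end{lemma}

\begin{proof}
Dividing by $h_L$, we may assume that all $h_i$ lie in $\St$. Fix $z\in\C_+$, and let $v$ and $w$ be the values of the numerator and the denominator at $z$. Both lie in $\Sigma_z$, so $|\arg v-\arg w|\le\pi-\arg z$. Next,
$$
\Im(v\bar w)=\sum_{i<l}\si_i\si_l(x_i-x_l)\Im\big(h_i(z)\overline{h_l(z)}\big)\ge0.
$$
Hence $v/w\in\Sigma_z$, and Lemma \ref{lemma2.A}(i) applies.
\end{proof}

\section{Sparse configurations and stochastic links}\label{sect3}

In sections \ref{sect3} and \ref{sect4} the parameter $q\in(0,1)$ is fixed, while the level $T$ ranges over $(0,1)$.

\subsection{The product at level $T$}

For formal power series we set
\begin{equation}\label{eq3.prod}
\Big(\sum_kA_kz^k\Big)*_T\Big(\sum_kB_kz^k\Big):=\sum_k\frac{(q;q)_k}{(T;q)_k}A_kB_kz^k.
\end{equation}
This product is bilinear and commutative. Replacing $z$ by $qz$ in one factor has the same effect on the product. Theorem \ref{thm1.A} asserts that $\Pi_m*_T\Pi_{m'}=\Pi_{m''}$.

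By the $q$-binomial theorem, the unit of $*_T$ is
$$
E_T(z):=\frac{(Tz;q)_\infty}{(z;q)_\infty}=\sum_{k\ge0}\frac{(T;q)_k}{(q;q)_k}z^k.
$$
Consequently,
\begin{equation}\label{eq3.table}
E_T(q^xz)*_TE_T(q^{x'}z)=E_T(q^{x+x'}z), \qquad x,x'\in\Z.
\end{equation}
This multiplication table does not depend on the level.

\subsection{The spaces $V_K(T)$ and the classes $\Cl_K(T)$}

For an integer $K\ge0$, let $V_K(T)$ be the space of series
\begin{equation}\label{eq3.V}
\Pi(z)=e(z)\,\frac{(Tq^Kz;q)_\infty}{(z;q)_\infty}, \qquad e\in\R[z], \quad \deg e\le K.
\end{equation}
We call $e$ the \emph{polynomial part} of $\Pi$ in $V_K(T)$.

\begin{lemma}\label{lemma3.A}
The series $E_T(q^xz)$, $0\le x\le K$, form a basis of $V_K(T)$. If $\Pi\in V_K(T)$ and $R\in V_L(T)$, then $\Pi*_TR\in V_{K+L}(T)$. If the polynomial parts of $\Pi$ and $R$ have degrees exactly $K$ and $L$, then that of $\Pi*_TR$ has degree exactly $K+L$.
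\end{lemma}

\begin{proof}
The series $E_T(q^xz)$ lies in $V_K(T)$ and has polynomial part $(z;q)_x(Tq^xz;q)_{K-x}$. These $K+1$ series are linearly independent, because the sequences $(q^{xk})_{k\ge0}$ are. This proves the first claim, and the second follows from \eqref{eq3.table}.

If $\Pi=\sum_xc_xE_T(q^xz)$, then the coefficient of $z^K$ in its polynomial part is
$$
(-T)^Kq^{K(K-1)/2}\sum_xc_xT^{-x}.
$$
By \eqref{eq3.table}, the last sum is multiplicative with respect to $*_T$. This gives the third claim.
\end{proof}

\begin{definition}
The class $\Cl_K(T)\subset V_K(T)$ consists of the series \eqref{eq3.V} with $e(z)=\prod_{j=0}^{K-1}(1-y_jz)$, where the sequence
\begin{equation}\label{eq3.seq}
y_{-1}:=q^{-1},\quad y_0,\ \dots,\ y_{K-1},\quad y_K:=Tq^K
\end{equation}
is positive and $q$-sparse. The numbers $y_0,\dots,y_{K-1}$ are called the \emph{particles} of $\Pi$ in $\Cl_K(T)$.
\end{definition}

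Write $y_j=q^jT^{F(j)}$. The sequence \eqref{eq3.seq} is $q$-sparse if and only if $0\le F(0)\le\dots\le F(K-1)\le1$. Therefore
\begin{equation}\label{eq3.class}
\Cl_K(T)=\{\Pi_m:\ m\in\Pf,\ [m]\subseteq[0,K]\},
\end{equation}
and $\Pi_m$ determines $m$.

\begin{lemma}\label{lemma3.B}
Let $\Pi\in\Cl_K(T)$ have particles $y_0,\dots,y_{K-1}$.

{\rm(i)} For each $j$, the series $\Pi(z)/(1-y_jz)$ lies in $\Cl_{K-1}(qT)$, and its particles are the $y_i$ with $i\ne j$.

{\rm(ii)} The series $\Pi(qz)$ lies in $\Cl_{K+1}(T)$, and its particles are $1,qy_0,\dots,qy_{K-1}$.
\end{lemma}

\begin{proof}
(i) A subsequence of a $q$-sparse sequence is $q$-sparse, and $Tq^K=(qT)q^{K-1}$.

(ii) We have $\Pi(qz)=(1-z)e(qz)(Tq^{K+1}z;q)_\infty/(z;q)_\infty$. The new sequence \eqref{eq3.seq} consists of $q^{-1}$ followed by $q$ times the old one.
\end{proof}

\subsection{The links}

Let $R\in\Cl_L(T)$ have particles $y_0,\dots,y_{L-1}$, and put $y_{-1}=q^{-1}$, $y_L=Tq^L$. Set
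\begin{equation}\label{eq3.Ri}
x_i:=qy_{i-1}, \qquad R_i(z):=\frac{R(qz)}{1-x_iz}, \qquad 0\le i\le L.
\end{equation}
By Lemma \ref{lemma3.B}, $R_i$ lies in $\Cl_L(qT)$, and its particles are the $x_l$ with $l\ne i$. We have
$$
\frac{R(z)}{R(qz)}=\prod_{i=0}^L\frac{1-y_iz}{1-x_iz}, \qquad x_0\ge y_0>x_1\ge\dots>x_L\ge y_L>0, \qquad \prod_{i=0}^L\frac{y_i}{x_i}=T.
$$
So Lemma \ref{lemma2.B}(i) gives
\begin{equation}\label{eq3.sigma}
R(z)=T\,R(qz)+(1-T)\sum_{i=0}^L\si_iR_i(z), \qquad \si_i\ge0.
\end{equation}
Setting $z=0$ shows that $\sum_i\si_i=1$. Thus the rule `go from $R$ to $R_i$ with probability $\si_i$' is a stochastic link $\Cl_L(T)\dashrightarrow\Cl_L(qT)$. The first identity below says that it preserves the normalized coefficients.

\begin{proposition}\label{prop3.A}
For any power series $A$,
\begin{equation}\label{eq3.link}
A*_TR=\sum_{i=0}^L\si_i\,(A*_{qT}R_i), \qquad (zA)*_TR=z\sum_{i=0}^L\si_ix_i\,(A*_{qT}R_i).
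\end{equation}
\end{proposition}

\begin{proof}
Write $R=\sum_k\frac{(T;q)_k}{(q;q)_k}r_kz^k$. From \eqref{eq3.sigma} and the relation $R_i(z)-R(qz)=x_izR_i(z)$ we get
\begin{align}
\sum_i\si_iR_i(z)&=\frac{R(z)-TR(qz)}{1-T}=\sum_k\frac{(qT;q)_k}{(q;q)_k}\,r_kz^k,\label{eq3.D0}\\
\sum_i\si_ix_iR_i(z)&=\frac{R(z)-R(qz)}{(1-T)z}=\sum_k\frac{(qT;q)_k}{(q;q)_k}\,r_{k+1}z^k.\label{eq3.D1}
\end{align}
Hence both sides of the first identity equal $\sum_kA_kr_kz^k$, and both sides of the second equal $\sum_kA_kr_{k+1}z^{k+1}$.
\end{proof}

\section{Deleting a particle}\label{sect4}

The following proposition is the central step of the paper.

\begin{proposition}\label{prop4.A}
Let $T\in(0,1)$, $K\ge1$, $L\ge0$. Let $\Pi\in\Cl_K(T)$ and $R\in\Cl_L(T)$, and let $y$ be a particle of $\Pi$. Then
\begin{equation}\label{eq4.A}
\frac{\big(\Pi/(1-yz)\big)*_TR}{\Pi*_TR}\in\St.
\end{equation}
\end{proposition}

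\begin{proof}
We use induction on $K+L$, for all levels $T$ at once.

Set $A:=\Pi/(1-yz)$. By Lemma \ref{lemma3.B}(i), $A\in\Cl_{K-1}(qT)$. Let $x_i$, $R_i$, $\si_i$ be attached to $R$ by \eqref{eq3.Ri} and \eqref{eq3.sigma}, and set
$$
h_i:=A*_{qT}R_i, \qquad 0\le i\le L.
$$
These series have constant term $1$. Since $\Pi=A-yzA$, Proposition \ref{prop3.A} shows that the ratio \eqref{eq4.A} equals
\begin{equation}\label{eq4.B}
\frac1{1-yzH(z)}, \qquad\text{where}\quad H=\frac{\sum_i\si_ix_ih_i}{\sum_i\si_ih_i}.
\end{equation}
By Lemmas \ref{lemma2.A}(ii) and \ref{lemma2.C}, it suffices to prove that $h_i/h_l\in\St$ for $i<l$.

If $L=0$, there are no such pairs. This covers the base $K+L=1$.

Let $L\ge1$ and $i<l$, so that $x_i>x_l$. From \eqref{eq3.Ri},
$$
R_i=R_l\,\frac{1-x_lz}{1-x_iz}=\frac{x_l}{x_i}\,R_l+\Big(1-\frac{x_l}{x_i}\Big)\frac{R_l}{1-x_iz}.
$$
Since the product is bilinear and commutative, this gives
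$$
\frac{h_i}{h_l}=\frac{x_l}{x_i}+\Big(1-\frac{x_l}{x_i}\Big)\,\frac{\big(R_l/(1-x_iz)\big)*_{qT}A}{R_l*_{qT}A}.
$$
Here $R_l\in\Cl_L(qT)$, the number $x_i$ is a particle of $R_l$, and $A\in\Cl_{K-1}(qT)$. So the last fraction has the form \eqref{eq4.A}, with $(T,K,L)$ replaced by $(qT,L,K-1)$. It lies in $\St$ by the induction hypothesis. Hence $h_i/h_l\in\St$.
\end{proof}

\section{Main result: positivity at the Macdonald level}\label{sect5}

\subsection{A criterion for sparseness}

\begin{lemma}\label{lemma5.A}
Let $W\in V_M(T)$ have constant term $1$ and polynomial part of degree exactly $M$. If $W(z)/W(qz)\in\St$, then $W\in\Cl_M(T)$.
\end{lemma}

\begin{proof}
The case $M=0$ is trivial, so let $M\ge1$. Write the polynomial part as $\prod_{j=0}^{M-1}(1-w_jz)$ with nonzero complex $w_j$. Then
$$
\frac{W(z)}{W(qz)}=\frac{(1-Tq^Mz)\prod_j(1-w_jz)}{(1-z)\prod_j(1-qw_jz)}.
$$
We apply Lemma \ref{lemma2.B}(ii) to the lists
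$$
\mathbf y=(w_0,\dots,w_{M-1},Tq^M), \qquad \mathbf x=(1,qw_0,\dots,qw_{M-1}).
$$

Suppose that some $w_j$ is not a positive real number, and choose such a $w_j$ of maximal modulus. It must be equal to its partner in $\mathbf x$. Then $w_j/q$ is also one of the $w$'s, which contradicts maximality. So we may assume $w_0\ge\dots\ge w_{M-1}>0$.

The largest entry of $\mathbf x$ is at least $w_0>qw_0$, hence it is $1$. The smallest entry of $\mathbf y$ is at most $qw_{M-1}<w_{M-1}$, hence it is $Tq^M$. Thus both lists are weakly decreasing as written, and they are ordered entry by entry:
$$
w_0\le1, \qquad w_{j+1}\le qw_j\quad(0\le j\le M-2), \qquad Tq^M\le qw_{M-1}.
$$
This is the definition of $\Cl_M(T)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1.A}}

Shifting $m$ by $1$ replaces $\Pi_m(z)$ with $\Pi_m(qz)$. So we may assume that $[m]=[0,K]$ and $[m']=[0,L]$. Set
$$
\Pi:=\Pi_m, \qquad R:=\Pi_{m'}, \qquad W:=\Pi*_TR.
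$$
By Lemma \ref{lemma3.A}, $W$ lies in $V_{K+L}(T)$ and its polynomial part has degree $K+L$.

Let $\Pi^+(z):=\Pi(qz)$. It lies in $\Cl_{K+1}(T)$; call its particles $x_0,\dots,x_K$. Formula \eqref{eq3.sigma}, applied to $\Pi$, reads
$$
\Pi=T\,\Pi^++(1-T)\sum_{i=0}^K\si_i\,\frac{\Pi^+}{1-x_iz}, \qquad \si_i\ge0.
$$
Since $W(qz)=\Pi^+*_TR$, we obtain
$$
\frac{W(z)}{W(qz)}=T+(1-T)\sum_{i=0}^K\si_i\,\frac{\big(\Pi^+/(1-x_iz)\big)*_TR}{\Pi^+*_TR}.
$$
The right-hand side lies in $\St$ by Proposition \ref{prop4.A}. By Lemma \ref{lemma5.A} and \eqref{eq3.class}, $W=\Pi_{m''}$ for a unique $m''\in\Pf$, and $[m'']\subseteq[0,K+L]$.

It remains to prove monotonicity. Let $m\preceq\wt m$, with both measures supported by $[0,K]$, $K\ge1$. The particles of $\Pi=\Pi_m$ and $\wt\Pi=\Pi_{\wt m}$ then satisfy $y_j\le\wt y_j$. Cutting the segment from $m$ to $\wt m$ into short pieces, we may assume that also $q\wt y_j<y_j$. Then
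$$
\wt y_0\ge y_0>\wt y_1\ge y_1>\dots>\wt y_{K-1}\ge y_{K-1}.
$$
By Lemma \ref{lemma2.B}(i),
$$
\Pi=s\,\wt\Pi+\sum_js_j\,\frac{\wt\Pi}{1-\wt y_jz}, \qquad s>0,\quad s_j\ge0.
$$
So Proposition \ref{prop4.A} gives $(\Pi*_TR)/(\wt\Pi*_TR)\in\St$. This ratio equals $\prod_j(1-w_jz)/(1-\wt w_jz)$, where $w_j$ and $\wt w_j$ are the particles of the two products in $\Cl_{K+L}(T)$. By Lemma \ref{lemma2.B}(ii), $w_j\le\wt w_j$ for all $j$. In view of \eqref{eq1.y}, this is the required inequality between distribution functions. \qed

\subsection{Large-$N$ limit of products of Macdonald polynomials}

This subsection explains the meaning of Theorem \ref{thm1.A}. It is not needed for the proofs in section \ref{sect6}. We use the notation of Macdonald \cite[ch.~VI]{Mac}.

Let $t\in(0,1)$. For a partition $\la$ with at most $N$ parts, set $X(\la):=(q^{\la_i}t^{N-i})_{i=1}^N$. Let $g_k=Q_{(k)}$ be the one-row Macdonald polynomials. Their generating function at $X(\la)=(X_1,\dots,X_N)$ is
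\begin{equation}\label{eq5.g}
\sum_{k\ge0}g_k(X(\la))z^k=\prod_{i=1}^N\frac{(tX_iz;q)_\infty}{(X_iz;q)_\infty}=\Pi_{m_\la}(z), \qquad\text{with } T=t^N.
\end{equation}
Indeed, the factors with $\la_i=j$ telescope to $(y_jz;q)_\infty/(qy_{j-1}z;q)_\infty$, where $y_j=y_j(m_\la)$.

Given two partitions $\la^1,\la^2$ with at most $N$ parts, define the Littlewood--Richardson weights $\mathsf w(\la)$ by
$$
\frac{P_{\la^1}}{P_{\la^1}(X(0))}\cdot\frac{P_{\la^2}}{P_{\la^2}(X(0))}=\sum_\la\mathsf w(\la)\frac{P_\la}{P_\la(X(0))}.
$$
They sum to $1$. We do not assume that they are nonnegative.

\begin{proposition}\label{prop5.B}
{\rm(i)} For any $N$ and $t$, the average $\sum_\la\mathsf w(\la)\Pi_{m_\la}$ at level $t^N$ has the form $\Pi_{m''}$ with $m''\in\Pf$.

{\rm(ii)} Let $N\to\infty$ and $t^N\to T\in(0,1)$. Suppose that the parts of $\la^1,\la^2$ stay bounded, and that $m_{\la^1}\to m$ and $m_{\la^2}\to m'$. Let $m''$ be as in Theorem \ref{thm1.A}, and write $g_k[m'']$ for the coefficient of $z^k$ in $\Pi_{m''}$. Then for any $k_1,\dots,k_r$
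$$
\sum_\la\mathsf w(\la)\prod_{i=1}^rg_{k_i}(X(\la))\;\longrightarrow\;\prod_{i=1}^rg_{k_i}[m''].
$$
\end{proposition}

\begin{proof}
The ratio $P_\la(X(\eta))/P_\la(X(0))$ is symmetric in $\la$ and $\eta$, see \cite[VI, (6.6)]{Mac}. Hence for any partition $\eta$ with at most $N$ parts
\begin{equation}\label{eq5.Q}
\sum_\la\mathsf w(\la)Q_\eta(X(\la))=\frac{Q_\eta(X(\la^1))\,Q_\eta(X(\la^2))}{Q_\eta(X(0))}.
\end{equation}

(i) For one-row $\eta$, \eqref{eq5.Q} and \eqref{eq5.g} say that the average equals $\Pi_{m_{\la^1}}*_{t^N}\Pi_{m_{\la^2}}$. Apply Theorem \ref{thm1.A}.

(ii) By the Cauchy identities, the matrix expressing the products $g_\eta=\prod_ig_{\eta_i}$ through the $Q$'s is the transpose of the matrix expressing the $P$'s through monomial symmetric functions. This matrix does not depend on $N$, and it tends to the identity as $t\to1$. Indeed, at $t=1$ the Macdonald operator is diagonal in the monomial basis, and its eigenvalues $\sum_iq^{\eta_i}$ are strictly monotone in the dominance order.

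Therefore the right-hand side of \eqref{eq5.Q} tends to
$$
\prod_i\frac{g_{\eta_i}[m]\,g_{\eta_i}[m']}{g_{\eta_i}[\delta_0]}=\prod_ig_{\eta_i}[m''].
$$
The averages of the $g_\eta$ are finite linear combinations of the left-hand sides, with a matrix tending to the identity. So they have the same limits.
\end{proof}

\begin{remark}\label{rem5.A}
Let $T=t^N$ and expand $\Pi_{m_\la}=\sum_xc_xE_T(q^xz)$, so that $\wh{m_\la}(k)=\sum_xc_xq^{kx}$. By \eqref{eq5.g} and the same symmetry,
$$
\sum_xc_xu^x=\frac{P_\la(ut^{N-1},t^{N-2},\dots,1)}{P_\la(t^{N-1},\dots,1)}
$$
for $u=q^k$, and hence for all $u$. Now let $t=q^\theta$ and $q\to1$. As we show in subsection \ref{sect6.1}, the left-hand side tends to $C_{m_\la}(u)$ with $\ga=\theta N$. This gives the description of $C_{m_\la}$ through Jack polynomials stated in subsection \ref{sect1.1.2}.
\end{remark}

\section{Degenerations}\label{sect6}

Throughout this section $\ga>0$ is fixed and $T=q^\ga$.

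\subsection{The quantized $\ga$-convolution}\label{sect6.1}

\begin{lemma}\label{lemma6.A}
For each $k$, the numbers $\kappa_1,\dots,\kappa_k$ and the first $k$ moments of $\rho_m$ are polynomials in each other. The polynomials do not depend on $m\in\Pf$.
\end{lemma}

\begin{proof}
Set
$$
f_m(\zeta):=\prod_{j\in\Z}\frac{\zeta-j-\ga F_m(j)}{\zeta-j-\ga\one_{j\ge0}}.
$$
By \eqref{eq1.c}, $f_m=\sum_xc_xf_{\delta_x}$. We expand in powers of $\zeta^{-1}$.

The coefficient of $\zeta^{-k}$ in $\log f_{\delta_x}$ is a polynomial in $x$ with leading term $\ga x^k/k$. So the coefficient of $\zeta^{-k}$ in $f_{\delta_x}$ is a polynomial with leading term $(\ga)_kx^k/k!$. Hence the first $k$ coefficients of $\log f_m$ and the first $k$ moments of $(c_x)$ are polynomials in each other. The latter are related to $\kappa_1,\dots,\kappa_k$ in the same way.

On the other hand,
$$
\frac{\zeta-\ga}{\zeta}\cdot\frac{f_m(\zeta)}{f_m(\zeta-1)}=\prod_{j\in\Z}\frac{\zeta-j-\ga F_m(j)}{\zeta-j-\ga F_m(j-1)}=\exp\Big(-\ga\int\frac{\rho_m(du)}{\zeta-u}\Big).
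$$
Since $\zeta^{-k}-(\zeta-1)^{-k}=-k\zeta^{-k-1}+\dots$, the coefficients of $\log f_m$ and the moments of $\rho_m$ are related by an invertible triangular affine map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.C}]
Let $[m]\subseteq[0,K]$ and write $\Pi_m=\sum_{x=0}^Kc_x(m;q)E_T(q^xz)$. Compare the polynomial parts at $z=q^{-\zeta}$:
$$
\prod_{j=0}^{K-1}\frac{1-q^{j+\ga F_m(j)-\zeta}}{\log q}=\sum_{x=0}^Kc_x(m;q)\prod_{j=0}^{K-1}\frac{1-q^{j+\ga\one_{j\ge x}-\zeta}}{\log q}.
$$
For $\zeta=0,\dots,K$ this is a triangular system. As $q\to1$, it converges to the nondegenerate system \eqref{eq1.c}, uniformly in $m$. So if $m_q\to m$, with supports in $[0,K]$, then $\sum_xc_x(m_q;q)u^x\to C_m(u)$.

Let $m,m'\in\Pf$. After shifts we may assume that their supports lie in $[0,K]$ and $[0,L]$. Let $m''_q$ be given by Theorem \ref{thm1.A}. By \eqref{eq3.table}, the sequence $c(m''_q;q)$ is the ordinary convolution of $c(m;q)$ and $c(m';q)$. The measures $m''_q$ are supported by $[0,K+L]$, so they have a limit point $m''$ as $q\to1$. Then $C_{m''}=C_mC_{m'}$, and the $\kappa_n$ add.

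In the general case, let $m_r$ and $m'_r$ be the images of $m$ and $m'$ under the map $x\mapsto\max(-r,\min(x,r))$, $r=1,2,\dots$\,. Let $m''_r$ be the measure just constructed for this pair. By dominated convergence, the moments of $\rho_{m_r}$ and $\rho_{m'_r}$ tend to those of $\rho_m$ and $\rho_{m'}$. By Lemma \ref{lemma6.A}, all moments of $\rho_{m''_r}$ converge. Hence the sequence $m''_r$ is tight. Along a subsequence it converges to a probability measure $m''$ on $\Z$, and then $\rho_{m''_r}\to\rho_{m''}$ weakly. By uniform integrability the moments converge to those of $\rho_{m''}$, and the relation between the $\kappa_n$ passes to the limit.
\end{proof}

\subsection{The $\ga$-convolution of compactly supported measures}

We go through the multiplicative convolution.

\begin{proposition}\label{prop6.A}
Let $\mu,\nu$ be probability measures with compact support in $(0,\infty)$. There is a unique probability measure $\omega=\mu\boxtimes_\ga\nu$ such that $d_k(\omega)=d_k(\mu)d_k(\nu)$ for all $k$. One has $[\omega]\subseteq[\mu]\cdot[\nu]$, and $\boxtimes_\ga$ is monotone.
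\end{proposition}

\begin{proof}
For $m\in\Pf$, let $q^m$ denote the image of $m$ under $j\mapsto q^j$. By \eqref{eq1.Pi},
$$
\log\Pi_m(z)=\sum_{k\ge1}\frac{z^k}k\sum_{j\in\Z}q^{jk}\big(1-q^{\ga kF_m(j)}\big).
$$
For fixed $k$ and $q\to1$, the inner sum equals
$$
(1+o(1))\,\ga k\log(1/q)\sum_jq^{jk}F_m(j)=(1+o(1))\,\frac{\ga k\log(1/q)}{1-q^k}\sum_jq^{jk}m(j),
$$
where $o(1)$ is uniform in $m$. Moreover, $(q^\ga;q)_k/(q;q)_k\to(\ga)_k/k!$. Comparing with \eqref{eq1.d} we conclude: if $q^{m_q}\to\mu$ weakly, with supports in a fixed compact set, then $\wh{m_q}(k)\to d_k(\mu)$.

Let $m_q$ and $m'_q$ be the images of $\mu$ and $\nu$ under $x\mapsto\lfloor\log_qx\rfloor$, and let $m''_q$ be given by Theorem \ref{thm1.A}. The measures $q^{m''_q}$ are supported by intervals shrinking to $[\mu]\cdot[\nu]$. Any weak limit point $\omega$ satisfies $d_k(\omega)=d_k(\mu)d_k(\nu)$. These relations determine the moments of $\omega$, and hence $\omega$ itself, because its support is compact. So $q^{m''_q}\to\omega$.

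The maps $x\mapsto\lfloor\log_qx\rfloor$ and $j\mapsto q^j$ both reverse the order $\preceq$, and this order is preserved by weak limits. So monotonicity follows from Theorem \ref{thm1.A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.B}{\rm(i)}]
For small $\eps>0$, let $\mu_\eps$ and $\nu_\eps$ be the images of $\mu$ and $\nu$ under $x\mapsto1+\eps x$. Let $\omega_\eps$ be the image of $\mu_\eps\boxtimes_\ga\nu_\eps$ under the inverse map. Dirichlet means commute with affine maps, so \eqref{eq1.MK} gives
$$
d_k(\omega_\eps)=\E\,(D_\mu+D_\nu+\eps D_\mu D_\nu)^k,
$$
where $D_\mu$ and $D_\nu$ are independent. As $\eps\to0$, the measures $\omega_\eps$ are supported by intervals tending to $[\mu]+[\nu]$. Any weak limit point $\omega$ satisfies \eqref{eq1.add}. As before, $\omega$ is unique and $\omega_\eps\to\omega$.
\end{proof}

This proof also shows that $\boxplus_\ga$ is monotone on compactly supported measures. By \eqref{eq1.add} and \eqref{eq1.MK}, it is commutative and associative, and it commutes with translations of either argument.

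\subsection{Extension to arbitrary probability measures}

For compactly supported $\mu$ and $z\in\C_+$ set, with the principal branch of the logarithm,
$$
\Phi_\mu(z):=\exp\Big(-\ga\int\log(z-x)\mu(dx)\Big)=\E\,(z-D_\mu)^{-\ga}.
$$
The second equality follows from \eqref{eq1.d} and \eqref{eq1.MK} for large $|z|$, and then by analytic continuation. Thus
\begin{equation}\label{eq6.Phi}
\Phi_{\mu\boxplus_\ga\nu}(z)=\E\,\Phi_\mu(z-D_\nu).
\end{equation}
The left-hand side does not vanish. For fixed $\mu$, $\nu$, and $z$, we may therefore define a linear functional on holomorphic functions $G$ in $\C_+$ by
$$
\mathcal L(G):=\frac{\E\,\big[(G\Phi_\mu)(z-D_\nu)\big]}{\Phi_{\mu\boxplus_\ga\nu}(z)}.
$$
It is continuous for locally uniform convergence, and $\mathcal L(1)=1$.

\begin{lemma}\label{lemma6.B}
If $\Im G\ge0$ on $\C_+$ and $G(iy)$ is bounded as $y\to+\infty$, then $\Im\mathcal L(G)\ge0$.
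\end{lemma}

\begin{proof}
By Nevanlinna's theorem,
$$
G(w)=c+\int_\R\Big(\frac1{a-w}-\frac a{1+a^2}\Big)\tau(da)
$$
with real $c$ and a positive measure $\tau$. There is no linear term, because $G(iy)$ is bounded. So it suffices to treat $G(w)=1/(a-w)$ with $a\in\R$.

For $0<p<1$ set $\mu_{p,a}:=(1-p)\mu+p\delta_a$ and $\omega_{p,a}:=\mu_{p,a}\boxplus_\ga\nu$. The measure $\omega_{p,a}$ depends weakly continuously on $a$, since its moments do. It increases with $a$ in the order $\preceq$. The function $x\mapsto\arg(z-x)$ is increasing. Hence
$$
a\mapsto-\ga\int\arg(z-x)\,\omega_{p,a}(dx),
$$
which is a continuous branch of $\arg\Phi_{\omega_{p,a}}(z)$, is nonincreasing.

Now differentiate \eqref{eq6.Phi} in $a$, using $\partial_a\Phi_{\mu_{p,a}}(w)=\ga p\,\Phi_{\mu_{p,a}}(w)/(w-a)$. We get
$$
\Im\frac{\E\big[\Phi_{\mu_{p,a}}(z-D_\nu)/(z-D_\nu-a)\big]}{\E\,\Phi_{\mu_{p,a}}(z-D_\nu)}\le0.
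$$
Letting $p\to0$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.B}{\rm(ii)}]
In steps (1) and (2) all measures have compact support. We write $\omega=\mu\boxplus_\ga\nu$ and $\wt\omega=\wt\mu\boxplus_\ga\nu$.

(1) \emph{The Kolmogorov metric.} Let $\eps:=\sup|F_{\wt\mu}-F_\mu|>0$. Cutting the segment from $\mu$ to $\wt\mu$ into equal pieces, we may assume that $\phi:=\pi\ga\eps<\pi/2$. Set $G:=\Phi_{\wt\mu}/\Phi_\mu$. Integration by parts shows that a continuous branch of $\arg G$ is given by the Poisson integral
\begin{equation}\label{eq6.Poisson}
\arg G(w)=\ga\int_\R\big(F_{\wt\mu}(x)-F_\mu(x)\big)\frac{\Im w}{|w-x|^2}\,dx.
\end{equation}
Hence $|\arg G|\le\phi$. Also $G(iy)\to1$ as $y\to+\infty$.

Apply Lemma \ref{lemma6.B} to $e^{i\phi}G$ and to $-e^{-i\phi}G$. It follows that
$$
\mathcal L(G)=\Phi_{\wt\omega}(z)/\Phi_\omega(z)
$$
lies in the sector $|\arg|\le\phi$, for every $z\in\C_+$. The branch of its argument given by the analogue of \eqref{eq6.Poisson} is continuous and vanishes at infinity, so it stays in $[-\phi,\phi]$. Thus the Poisson integral of $F_{\wt\omega}-F_\omega$ is bounded by $\eps$ in absolute value. Therefore $|F_{\wt\omega}-F_\omega|\le\eps$.

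(2) \emph{The L\'evy metric.} Suppose that $F_\mu(x)\le F_{\wt\mu}(x+\eps)+\eps$ for all $x$. Let $\mu_1$ be the translate of $\wt\mu$ by $-\eps$, and let $\mu_2$ have distribution function $\max(F_\mu,F_{\mu_1})$. Then $\mu_2\preceq\mu$ and $|F_{\mu_2}-F_{\mu_1}|\le\eps$. By monotonicity, step (1), and translation covariance,
$$
F_\omega(x)\le F_{\mu_2\boxplus_\ga\nu}(x)\le F_{\mu_1\boxplus_\ga\nu}(x)+\eps=F_{\wt\omega}(x+\eps)+\eps.
$$
Exchanging $\mu$ and $\wt\mu$, we obtain \eqref{eq1.contr} for the L\'evy metric.

(3) \emph{The extension.} The L\'evy metric is complete and induces the weak topology, and compactly supported measures are dense. By step (2) and commutativity, $\boxplus_\ga$ is jointly Lipschitz. So it has a unique continuous extension, which is commutative and associative and satisfies \eqref{eq1.contr} for the L\'evy metric.

Finally, the maps $x\mapsto\max(-r,\min(x,r))$ preserve the order $\preceq$ and do not increase Kolmogorov distances. Both the order and an upper bound on the Kolmogorov distance survive weak limits. Letting $r\to\infty$ gives monotonicity and \eqref{eq1.contr} for the Kolmogorov metric in general.
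\end{proof}

\section{Concluding remarks}\label{sect7}

\subsection{From the classical to the free convolution}

It is shown in \cite{BCG} that the moments defined by \eqref{eq1.add} tend to those of the classical convolution $\mu*\nu$ as $\ga\to0$, and to those of the free convolution $\mu\boxplus\nu$ as $\ga\to\infty$. The bound on the support in Theorem \ref{thm1.B} and the estimate \eqref{eq1.contr} do not depend on $\ga$. The same estimate holds for $*$ and, by \cite{BV}, for $\boxplus$. Consequently, for \emph{arbitrary} probability measures $\mu$ and $\nu$, the map $\ga\mapsto\mu\boxplus_\ga\nu$ is a weakly continuous path of probability measures from $\mu*\nu$ to $\mu\boxplus\nu$.

\subsection{The domain of the quantized convolution}\label{sect7.2}

The case $k=2$ of Lemma \ref{lemma6.A} reads
$$
\operatorname{Var}(\rho_m)=(\ga+1)\operatorname{Var}(c)+\ga^2/12,
$$
where $c=(c_x)$. So the quantized convolution adds the variances and subtracts $\ga^2/12$. For two point masses the result would have negative variance. Thus Theorem \ref{thm1.C}, which covers all limit shapes of signatures with finite moments, cannot be extended to all probability measures on $\R$.

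\subsection{An example}\label{sect7.3}

Let $\ga=1$ and $m=m'=\frac12(\delta_0+\delta_2)$. Then $C_m(u)=(3+2u+3u^2)/8$. For $C_m^2$, the right-hand side of \eqref{eq1.c} has the four zeros $2\pm\frac12\sqrt{7\pm3\sqrt3}$. Hence $m''$ gives the points $0,\dots,4$ the approximate weights
$$
0.254,\quad 0.075,\quad 0.343,\quad 0.075,\quad 0.254.
$$

Now keep the coefficients $c=(\frac38,\frac14,\frac38)$ but take $\ga=2$. The right-hand side of \eqref{eq1.c} becomes $(\zeta-\frac32)^2$, whose zeros are not separated. By \eqref{eq3.D0}, averaging over the link keeps the coefficients $c_x$ and replaces $\ga$ by $\ga+1$. So, for $q$ close to $1$, the average $\sum_i\si_iR_i$ can lie outside $\Cl_L(qT)$, although every $R_i$ lies in this class. This is why the induction in section \ref{sect4} is applied to the individual $R_i$.

\end{document}
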